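\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\s}{{\mathbf s}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The full cluster modular group of the dimer model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convex integral polygon $N$ determines, through the dimer model, a mutation class of quivers. We compute its cluster modular group, with mutations allowed at all vertices, for every $N$ with at least two interior lattice points. It is the semidirect product of the group of degree zero divisor classes at infinity on the spectral curve and an explicit finite group. We also decide when two such polygons give the same mutation class. The proofs rest on the fact that every cluster variable specializes to a holomorphic theta function.
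\end{abstract}

\section{Introduction}

Domino-shuffling and its relatives are sequences of local moves that take a bipartite graph on a torus back to itself. Goncharov and Kenyon \cite{GK} showed that these moves are mutations of a quiver whose vertices are the faces of the graph. George and Inchiostro \cite{GI} computed the resulting (2-2) cluster modular group $G_N$, proving a conjecture of Fock and Marshakov \cite{FM}. However, a local move exists only at a quadrilateral face, whereas the quiver can be mutated at any vertex. The other mutations in general leave the class of bipartite torus graphs, and a long sequence of them may still return to the initial quiver. In this paper we find all the ways in which this can happen.

Let $\Gamma$ be a minimal bipartite graph on a torus $\T$ with Newton polygon $N$, and let $g$ be the number of interior lattice points of $N$. A \textit{cluster transformation} is a sequence of mutations of the quiver of $\Gamma$ followed by an isomorphism with the initial quiver. It induces a birational automorphism of the torus of face variables. These automorphisms form the \textit{cluster modular group} $\cG_N$ of Fock and Goncharov \cite{FG}.

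If $g=0$, the quiver has no arrows and $\cG_N$ consists of signed permutations. If $g=1$, the quiver is of $q$-Painlev\'e type. In that case extended affine Weyl groups were embedded in $\cG_N$ in \cite{BGM,Miz}, and the whole cluster modular groupoid has recently been determined in \cite{qP}. For $g\ge2$, to our knowledge only subgroups were known. Marshakov and Semenyakin \cite{MS} studied them for rectangles. George and Ramassamy \cite{GR} computed, for every $N$, the group generated by local moves and geometric $R$-matrix transformations, which are sequences of mutations by \cite{ILP}. We determine the whole group for all $g\ge 2$.

Let $Z$ be the set of zig-zag paths of $\Gamma$. Their classes $[\alpha]\in H:=H_1(\T,\Z)$ are the primitive edge vectors of $N$. Embed $H$ in the group $\Z^Z_0$ of integer combinations of zig-zag paths with coefficient sum zero by $\gamma\mapsto\sum_\alpha\langle\alpha,\gamma\rangle\alpha$, and set
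\[
A_N:=\Z^Z_0/H .
\]
Let $\Sym(N)$ be the group of permutations $\sigma$ of $Z$ for which there is $M_\sigma\in GL(H)$ with $[\sigma\alpha]=M_\sigma[\alpha]$ for all $\alpha$. Thus $\Sym(N)\cong\big(\prod_E S_{|E|}\big)\rtimes\Aut(N)$, where $E$ runs over the sides of $N$, $|E|$ is the integral length, and $\Aut(N)$ is the group of affine lattice symmetries of $N$. Define
\[
W_N:=\{\det(M_\sigma)\,\sigma:\ \sigma\in \Sym(N)\}\subset\Aut(A_N).
\]

Call $N$ \textit{hyperelliptic} if its interior lattice points are collinear. Such a polygon is the convex hull of three rows of lattice points, with the interior points in the middle row. Let $N^\flat$ be obtained by shrinking the top row to its left end point and extending the bottom row to the right by the same length. For all other polygons put $N^\flat:=N$.

\begin{theorem}[cf. Theorem \ref{main}]\label{intromain}
If $g\ge2$, then
\[
\cG_N\cong A_{N^\flat}\rtimes W_{N^\flat}.
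\]
Here $W_{N^\flat}\cong\Sym(N^\flat)$, unless $N$ is hyperelliptic and has no side parallel to its line of interior points. In that case $W_{N^\flat}$ is the quotient of $\Sym(N^\flat)$ by a subgroup of order two.
\end{theorem}

\begin{corollary}
If $g\geq2$, then $\cG_N$ is virtually abelian of rank $|Z|-3$. It is finite exactly when $N$ is a triangle with primitive sides. If $N$ is not hyperelliptic, the group $A_N\rtimes\prod_ES_{|E|}$ of \cite{GR} has index $|\Aut(N)|$ in $\cG_N$.
\end{corollary}

The same argument shows how much of the polygon the quiver remembers.

\begin{theorem}[cf. Theorem \ref{equiv}]
Let $N$ and $N'$ have at least two interior lattice points. Their quivers are mutation equivalent if and only if $N^\flat$ and $N'^\flat$ are related by an affine lattice automorphism.
\end{theorem}

The proof has two parts. The first, in Section \ref{sec:real}, constructs cluster transformations and relies on \cite{GI,GR,GS}. The second, in Section \ref{sec:upper}, shows that there are no others. The difficulty is that an arbitrary sequence of mutations has no visible relation to the spectral curve $C$. Fock \cite{Fock} expressed the face variables through theta functions of $C$ and showed that local moves respect this form. In Section \ref{sec:theta} we show that \textit{every} cluster variable becomes a holomorphic theta function. It follows that every cluster transformation preserves the integrable system and matches theta divisors. The Torelli theorem then gives an isomorphism of spectral curves, and a result proved in Section \ref{sec:tech} lets us recognize the points at infinity.

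Here is what Theorem \ref{intromain} gives for some families of polygons.

\paragraph{Triangles.} For the Newton polygon of the Klein quartic $z^3w+w^3+z$, we get $\cG_N\cong\Z/7\rtimes\Z/3$. For the standard triangle with sides of length $m\ge4$, we get $A_N\rtimes(S_m^3\rtimes S_3)$.

\paragraph{Quadrilaterals.} For an $m\times m'$ rectangle with $m,m'\ge3$, the finite factor is $(S_m^2\times S_{m'}^2)\rtimes\Aut(N)$. For an $m\times2$ rectangle with $m\geq3$, it is the product of $S_{2m}$ and the dihedral group of order $8$, which is larger than $\Sym(N)$.

\paragraph{Higher degree polygons.} If $N$ is not hyperelliptic, has primitive sides and has no symmetry, then $\cG_N\cong A_N=G_N$. So for such polygons the additional mutations give nothing new.

\section{Background}

\paragraph{Some basic notation.} From now on $g\ge2$. Let $T:=\operatorname{Hom}(H,\C^*)$, with characters $\chi^m$ for $m\in H$. If $N$ is hyperelliptic, we put its interior points on the line $y=1$. Then $N$ lies in the strip $0\le y\le2$. Indeed, a lattice point of $N$ outside the strip would span, with two adjacent interior points, a triangle of area at least $1$, and this triangle would contain an interior lattice point of $N$ off the line.

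\subsection{Combinatorial objects}

A \textit{zig-zag path} turns maximally left at white vertices and maximally right at black vertices. A bipartite torus graph is \textit{minimal} if the lifts of its zig-zag paths to the plane form no closed loops, self-intersections or parallel bigons. Any two minimal graphs with Newton polygon $N$ are related by isotopy and \textit{elementary transformations}, namely spider moves and the shrinking or expanding of $2$-valent vertices \cite[Theorem 2.5]{GK}. A minimal graph is \textit{isoradial} if any two lifted zig-zag paths cross at most once. Every $N$ is the Newton polygon of an isoradial graph; see \cite{Gul} and the account in \cite{Bro}. We write $Z_E\subset Z$ for the zig-zag paths belonging to the side $E$.

\paragraph{The quiver.} Let $I$ be the set of faces, and let $\partial i$ be the counterclockwise boundary of $i\in I$. Orient the edges from black to white. Let $\nu_i(e)$ be the number of sides of the edge $e$ that lie on $i$, and extend $\nu_i$ linearly to $1$-chains. It vanishes on zig-zag paths. The quiver of $\Gamma$ is the skew-symmetric matrix $B$ with entries $b_{ij}:=-\nu_i(\partial j)$. By \cite{GK}, we have $|I|=2\operatorname{Area}(N)=2g+|Z|-2$ and $\operatorname{rank}B=2g$.

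\paragraph{The discrete Abel map.} Following \cite{Fock}, assign to each face of the lifted graph an element $\tilde d\in\Z^Z_0$, in such a way that $\tilde d$ changes by $\sum_\alpha\langle\alpha,\gamma\rangle\alpha$ along a path $\gamma$ between faces. This descends to a map $d:I\to A_N$, unique up to a constant. We call $d(i)$ the \textit{label} of $i$.

Let $\alpha_1,\beta_1,\dots,\alpha_l,\beta_l$ be the zig-zag paths at the successive corners of a face $j$, with the $\alpha_r$ at black corners. With the appropriate sign for $\langle\cdot,\cdot\rangle$, the successive neighbours of $j$ have labels $d(j)+\alpha_r-\beta_r$ and $d(j)+\alpha_{r+1}-\beta_r$. Hence
\begin{equation}\label{balance}
\sum_ib_{ij}=0,\qquad\sum_ib_{ij}\,d(i)=0 .
\end{equation}

\begin{lemma}\label{labels}
The differences of labels generate $A_N$. Adjacent faces have different labels. If $\Gamma$ is isoradial, then $d$ is injective.
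\end{lemma}
\begin{proof}
Labels of adjacent faces differ by $\alpha-\beta$, where $\alpha$ and $\beta$ cross at the common edge. Any two zig-zag paths with independent classes cross, which gives the first claim. Minimality gives $\alpha\ne\beta$, and $\alpha-\beta\in H$ would force $N$ to have lattice width one. This gives the second claim. Two faces with the same label have lifts lying on the same side of every lifted zig-zag path. In the isoradial case these lifts have the same centre in the rhombic embedding of \cite{KS}, so they coincide.
\end{proof}

\subsection{Cluster algebras}

We use the cluster algebra of $B$ with principal coefficients $y_i$ \cite{FZ}. A seed $\s$ has a matrix $B_\s$, cluster variables $x_{i;\s}$, $c$-vectors $\mathbf c_{j;\s}$, and variables
\[
X_{j;\s}:=y^{\mathbf c_{j;\s}}\prod_ix_{i;\s}^{\,b_{ij;\s}} .
\]
We omit $\s$ for the initial seed, or when it is clear. Mutation at $k$ is given by $X_k'=X_k^{-1}$ and
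\begin{equation}\label{mutation}
x_kx_k'=y^{[-\mathbf c_k]_+}\prod_ix_i^{[-b_{ik}]_+}\,(1+X_k),\qquad X_j'=X_jX_k^{[b_{kj}]_+}(1+X_k)^{-b_{kj}}\quad(j\neq k).
\end{equation}
We have $x_{i;\s}=x^{\mathbf g_{i;\s}}F_{i;\s}(X)$, where the polynomial $F_{i;\s}$ has constant term $1$ and nonnegative integer coefficients \cite{FZ,DWZ,LS}. The $\mathbf g_{i;\s}$ and the $\mathbf c_{j;\s}$ are dual bases of $\Z^I$ \cite{NZ}.

\paragraph{Gradings.} Let $k$ be a map from $I$ to an abelian group with $\sum_ib_{ij}k(i)=0$ for all $j$. Give $x_i$ weight $k(i)$ and $y_i$ weight $0$. Then every $x_{i;\s}$ is homogeneous, say of weight $k_\s(i)$, and $k_\s$ satisfies the same condition for $B_\s$. If $k$ is integer valued, (\ref{mutation}) gives
\begin{equation}\label{casimir}
\prod_jX_{j;\s}^{\,k_\s(j)}=X^k=y^k .
\end{equation}
The monomials $X^k$ with $k\in\ker B$ are the \textit{Casimirs}. By (\ref{balance}) we may take $k(i)=(1,d(i))\in\Z\oplus A_N$. The weight of a cluster variable for this grading is its \textit{class}, and the two components are its \textit{degree} and its \textit{label}.

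\paragraph{Cluster transformations.} Let $\cX=(\C^*)^I$ have coordinates $X_i$. Let $\Gamma'$ be a second graph, whose data we mark with primes. A \textit{cluster transformation} $\varphi:\Gamma\to\Gamma'$ is a seed $\s$ together with a bijection between its vertices and $I'$ under which $B_\s=B'$. It defines a birational map $\varphi:\cX\dashrightarrow\cX'$ by $\varphi^*X_j'=X_{j;\s}$. The group $\cG_N$ consists of the field automorphisms $\varphi^*$ with $\Gamma'=\Gamma$.

\subsection{The dimer model}\label{sec:dimer}

Let $\delta=(1,\dots,1)$ and $\cX^1:=\{X^\delta=1\}\subset\cX$. Taking weights of faces identifies $\cX^1$ with $H^1(\Gamma,\C^*)/T$. We use the following facts from \cite{GK,Bro,GGK}.
\begin{enumerate}
\item The characteristic polynomial $P=\sum_mp_m\chi^m$ has Newton polygon $N$. Up to sign, $p_m$ is the sum of the weights of the dimer covers of class $m$.
\item For a vertex $m$ of $N$, there is exactly one such cover.
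\item The part of $P$ on a side $E$ is a monomial times $\prod_{\alpha\in Z_E}(1+u_\alpha\chi^{[\alpha]})$, where $u_\alpha$ is the weight of $\alpha$ up to sign.
\end{enumerate}

Let $\cP$ be the space of Laurent polynomials with Newton polygon $N$, together with such a factorization on each side. Separating the boundary terms $P_\partial$ from the interior coefficients gives $\cP=\cP_\partial\times\C^g$. Here $\cP_\partial$ is a torus, with coordinates one vertex coefficient and the $u_\alpha$, subject only to $\prod_\alpha u_\alpha=1$. Let $\cM$ be the birational quotient of $\cP$ by the rescaling action of $\C^*\times T$, which is generically free. The characteristic polynomial defines a map $\cX^1\dashrightarrow\cM$.

The invariant rational functions on $\cP_\partial$ are generated by the monomials $\prod u_\alpha^{n_\alpha}$ with $\sum n_\alpha[\alpha]=0$. These are Casimirs up to sign, because $\nu_i(\alpha)=0$. They form a group of rank $|Z|-3$, and so do the Casimirs restricted to $\cX^1$. Hence every Casimir is a function on $\cM$ that is independent of the interior coefficients.

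\paragraph{The spectral transform.} A general point of $\cP$ defines a smooth projective curve $C$ of genus $g$, whose points at infinity are identified with $Z$. The divisors of the characters form the subgroup $H\subset\Z^Z_0$, so $A_N$ maps to the Jacobian $J$ of $C$. Let $\theta$ be the theta function and $\mathsf E$ the prime form.

\begin{theorem}[Fock \cite{Fock}; see also \cite{BCT}]\label{fock}
For a face $j$ with corners $\alpha_1,\beta_1,\dots,\alpha_l,\beta_l$, put $v=t+\tilde d(j)$ and
\begin{equation}\label{fockformula}
X_j=(-1)^{l+1}\prod_{r=1}^l\frac{\mathsf E(\alpha_r,\beta_r)}{\mathsf E(\beta_r,\alpha_{r+1})}\cdot\frac{\theta(v+\alpha_{r+1}-\beta_r)}{\theta(v+\alpha_r-\beta_r)} .
\end{equation}
These are rational functions of $t\in J\cong\operatorname{Pic}^{g-1}(C)$. They define a birational map over $\cM$ from the family of the varieties $\operatorname{Pic}^{g-1}(C)$ to $\cX^1$.
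\end{theorem}

Write $\Theta_a:=\{t:\theta(t+a)=0\}$ for $a\in J$. Then (\ref{fockformula}) gives
\begin{equation}\label{divX}
\dv X_j=\sum_ib_{ij}\,\Theta_{d(i)}\qquad\text{on }J.
\end{equation}

\subsection{Algebraic geometry background}

The $\Theta_a$ are prime divisors, and no two of them are linearly equivalent. By the Torelli theorem, an isomorphism of principally polarized Jacobians is $\pm\kappa_*$ for an isomorphism $\kappa$ of curves. The canonical map of $C$ is given by the interior monomials \cite{Kho}, so $C$ is hyperelliptic exactly when $N$ is. We then denote the hyperelliptic involution by $\iota$. It acts on $J$ as $-1$.

\begin{lemma}\label{triple}
Let $p,p',p''$ be distinct points of $C$. If $r,r',r''\in C$ satisfy $r-r'\sim p-p'$ and $r-r''\sim p-p''$, then $r=p$.
\end{lemma}
\begin{proof}
Otherwise $p+r'$ and $r+p'$ are distinct linearly equivalent divisors, so $C$ is hyperelliptic and $p'=\iota r$. Likewise $p''=\iota r$, a contradiction.
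\end{proof}

The next result is proved in Section \ref{sec:tech}, independently of the sections in between.

\begin{theorem}\label{tech}
For a very general point of $\cP$, the following hold.
\begin{enumerate}
\item The map $A_N\to J$ is injective.
\item Let $p,p',p''\in C$ be distinct, with $p-p'$ and $p-p''$ in $A_N$. Then either $p\in Z$, or $N$ is hyperelliptic and $\iota p\in Z$.
\end{enumerate}
\end{theorem}

\section{Cluster variables as theta functions}\label{sec:theta}

In this section $\Gamma$ is isoradial and $C$ is very general. By Lemma \ref{labels} and Theorem \ref{tech}, the divisors $\Theta_{d(i)}$ are pairwise distinct.

\begin{lemma}\label{minusone}
We have $X_j=-1$ at a general point of $\Theta_{d(j)}$.
\end{lemma}
\begin{proof}
When $\theta(v)=0$, Fay's trisecant identity \cite{Fay} says that the kernel $\theta(v+\alpha-\beta)/\mathsf E(\alpha,\beta)$ has rank at most one. Write it as $s(\alpha)s'(\beta)$. Since $\mathsf E$ is antisymmetric, the $r$th factor in (\ref{fockformula}) equals $-s(\alpha_{r+1})/s(\alpha_r)$. So $X_j=(-1)^{l+1}(-1)^l$.
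\end{proof}

Specialize the coefficients to $R:=\Z[y^{\pm1}]/(y^\delta-1)$. Define the Laurent rings and the \textit{upper bounds}
\[
L_\s:=R[x_{i;\s}^{\pm1}:i\in I],\qquad\cU_\s:=L_\s\cap\bigcap_kL_{\mu_k\s}.
\]
Write $L$ and $\cU$ for those of the initial seed. All cluster variables lie in $\cU$ by the Laurent phenomenon.

Choose a lift of each face, and put $\theta_i(t):=\theta(t+\tilde d(i))$ for $t\in\C^g$. By (\ref{divX}), the functions $X_j(t)\prod_i\theta_i(t)^{-b_{ij}}$ are holomorphic and nowhere zero, and their product is $1$. Sending $y_j$ to these functions and $x_i$ to $\theta_i$ defines a homomorphism from $L$ to the meromorphic functions on $\C^g$. It sends $X_j$ to $X_j(t)$.

\begin{proposition}\label{theta}
Every element of $\cU$ is sent to an entire function. A cluster variable of class $(k,a)$ is sent to a nonzero function, whose divisor descends to $J$ and is linearly equivalent to $(k-1)\Theta_0+\Theta_a$. In particular:
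\begin{enumerate}
\item $k\ge0$;
\item if $k=0$, then $a=0$;
\item if $k=1$, then the divisor is $\Theta_a$.
\end{enumerate}
\end{proposition}
\begin{proof}
Poles can occur only along the $\Theta_{d(j)}$. By \cite[Lemma 4.1]{BFZ}, we have $\cU\subset R[x_j,x_j',x_i^{\pm1}:i\neq j]$ for each $j$. At a general point of $\Theta_{d(j)}$, the $\theta_i$ with $i\ne j$ are nonzero and $\theta_j$ vanishes to first order. The image of $x_j'$ is holomorphic there by (\ref{mutation}) and Lemma \ref{minusone}. So there are no poles.

Let $x^{\mathbf g}F(X)$ be a cluster variable. Since $F(1,\dots,1)>0$, the polynomial $F$ does not vanish identically on $\cX^1$, hence not on a very general $J$. The divisor of the image is $\sum_i\mathbf g(i)\Theta_{d(i)}+\dv F(X)$, and the theorem of the square gives its class. The three consequences hold because this divisor is effective and $h^0(J,\Theta_a)=1$.
\end{proof}

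\begin{corollary}\label{upper}
In any seed, a vertex whose variable has positive degree has a nonzero row in $B_\s$. Moreover $\cU_\s=\cU$ for all $\s$.
\end{corollary}
\begin{proof}
Suppose $\deg x_{k;\s}>0$. By Proposition \ref{theta}, both monomials in the exchange relation at $k$ have positive degree. So $k$ is joined to two other vertices of positive degree, one in each direction.

By (\ref{casimir}), $\delta=\sum_j\deg(x_{j;\s})\,\mathbf c_{j;\s}$. Therefore at least one of these coefficients is positive, and hence at least three are. Thus any two $c$-vectors of $\s$ are linearly independent modulo $\delta$, and the binomials $1+X_{j;\s}$ are pairwise coprime over $R$. Upper bounds are invariant under mutation between seeds with pairwise coprime exchange polynomials \cite[Theorem 1.5]{BFZ}.
\end{proof}

Call a monomial $h=\prod_mp_m^{k_m}$ a \textit{Hamiltonian} if $\sum k_m=0$, $\sum k_mm=0$, and $k_m\ge0$ whenever $m$ is not a vertex of $N$. It is a Laurent polynomial on $\cX^1$. The field $\C(\cM)$ is algebraic over the field generated by the Hamiltonians.

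\begin{lemma}\label{ham}
For any face $i$, a Hamiltonian is an integer combination of terms $X^v(1+X_i)^e$ with $e\ge0$ and $e+\sum_jb_{ij}v_j\ge0$.
\end{lemma}
\begin{proof}
Let the face $i$ have $2l_i$ edges. A dimer cover $D$ has $\nu_i(D)\le l_i$, with equality only if it contains alternate edges of $i$. In that case, rotating these edges gives another cover with the same class and the same $\nu_i$, and multiplies the weight by $X_i^{\pm1}$. So the part of $p_m$ with $\nu_i=l_i$ is divisible by $1+X_i$.

A cover $D$ at a vertex of $N$ is unique in its class, so $\nu_i(D)\le l_i-1$ for all $i$. Both $\sum_i\nu_i(D)$ and $\sum_i(l_i-1)$ equal the number of vertices of $\Gamma$, the latter by Euler's formula. Hence $\nu_i(D)=l_i-1$.

Since $\sum k_m=0$, it follows that for $e>0$ the part of $h$ with $\nu_i=e$ is divisible by $(1+X_i)^e$. Finally, $X^v$ has $\nu_i=-\sum_jb_{ij}v_j$.
\end{proof}

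The last lemma of this section lets us pass from $\cX^1$ back to $\cX$.

\begin{lemma}\label{rigid}
Suppose that all $x_{i;\s}$ have degree one, and that every $X_{j;\s}$ restricts to a monomial $X^v$ on $\cX^1$. Then the $X_{j;\s}$ are a permutation of the $X_j$ as functions on $\cX$.
\end{lemma}
\begin{proof}
Suppose that a prime element of $L$ divides $F_{i;\s}(X)$, and let $\omega$ be its valuation. The ring $\cU=\cU_\s$ is a finite intersection of unique factorization domains, hence a Krull domain, and $L$ is a localization of it. So $\omega$ is the valuation of a height one prime of $\cU$. By \cite[Theorem 12.3]{Mat}, it is then the valuation of a height one prime of $L_\s$ or of some $L_{\mu_k\s}$.

In that ring all but at most one of the variables of $\s$ are units. Since $\omega(x_{i;\s})>0$, we get $\omega(X_{j;\s})=b_{ij;\s}\,\omega(x_{i;\s})$ for all $j$. This is nonzero for some $j$ by Corollary \ref{upper}. But $X_{j;\s}$ is a unit of $L$, a contradiction.

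So $F_{i;\s}(X)$ is a unit of $L$, and $F_{i;\s}(1,\dots,1)=\pm1$. By positivity, $F_{i;\s}=1$. Proposition \ref{theta} now shows that $\mathbf g_{i;\s}$ has nonnegative entries, and their sum is $1$. Hence the $g$-vectors, and so also the $c$-vectors, are a permutation of the standard basis. As all $F_{i;\s}$ equal $1$, we have $X_{j;\s}=X^{\mathbf c_{j;\s}}$.
\end{proof}

\section{Constructing cluster transformations}\label{sec:real}

Shrinking or expanding a $2$-valent vertex changes neither $B$ nor $d$. In a spider move at $j$, consecutive neighbours of $j$ share an edge either before or after the move, so they are distinct by Lemma \ref{labels}. Hence no arrows at $j$ cancel, and the move is the mutation of $B$ at $j$. The new face has label $d(j)+\alpha_1+\alpha_2-\beta_1-\beta_2$, which is the label of $x_j'$. Thus every minimal graph with polygon $N$ gives a seed whose classes are $(1,d(i))$ for a discrete Abel map $d$ of that graph.

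\subsection{Realizing affine maps}

Say that an affine automorphism $\tau$ of $A_N$ is \textit{realized} if there is a cluster transformation $\Gamma\to\Gamma$ for which $x_{i;\s}$ has class $(1,\tau(d(i)))$ for all $i$. The map $\tau$ extends to an automorphism of $\Z\oplus A_N$, and applying this automorphism to the classes commutes with mutation. So the realized maps form a group, which does not depend on the choice of $\Gamma$.

We need a mutation sequence of Goncharov and Shen; see also \cite{ILP,MOT}.

\begin{theorem}[{\cite[Theorem 7.7]{GS}}]\label{cycle}
Let the vertices $1,\dots,\ell$ of a quiver span an oriented cycle $i\to i+1$, with no arrows if $\ell=2$. Suppose that the arrows between the cycle and the other vertices come from a family of paths $i+1\to v\to i$ by cancelling $2$-cycles. Let $Q_i$ be the product of the $x_v$ over the paths ending at $i$, and let $Q:=\gcd(Q_1,\dots,Q_\ell)$. Then there is a sequence of mutations and a transposition of vertices of the cycle which preserves the quiver. In the cluster algebra without coefficients, it multiplies each of $x_1,\dots,x_\ell$ by $Q^{-1}\sum_iQ_i/(x_ix_{i+1})$.
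\end{theorem}

\begin{proposition}\label{realize}
Every affine automorphism of $A_N$ with linear part in $W_N$ is realized.
\end{proposition}
\begin{proof}
Steps 1 and 2 translate the constructions of \cite{GI} and \cite{GR} into labels. Fix a side $E$. The lifts of the paths in $Z_E$ cut the plane into strips. Number the lifts and the strips by $r\in\Z$, so that the $Z_E$-component of $\tilde d$ on the $r$th strip is $s_r$, with $s_r-s_{r-1}=\alpha_r$. Here $\alpha_r\in Z_E$ depends only on $r$ modulo $|E|$.

Let $\pi_E$ be the affine map of $\Z^{Z_E}$ with $s_r\mapsto s_{r+1}$ for all $r$. If $|E|\ge2$, let $\rho_{E,r}$ be the affine reflection that adds $\alpha_{r+1}-\alpha_r$ to $s_{r'}$ for $r'\equiv r$ and fixes the other $s_{r'}$. The $\rho_{E,r}$ are the Coxeter generators of the affine symmetric group $\Z_0^{Z_E}\rtimes S_{|E|}$, and conjugation by $\pi_E$ permutes them cyclically.

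\textit{Step 1.} Let $f$ be an integer function on the sides with sum zero. By \cite[Section 3]{GI}, there is a sequence of elementary transformations and isotopies from $\Gamma$ to itself that shifts the lifted paths of each side $E$ by $f(E)$ steps. So $\prod_E\pi_E^{f(E)}$ is realized for every such $f$.

\textit{Step 2.} Suppose $|E|\ge2$. By \cite{GR}, there is a minimal graph with polygon $N$ in which the strip between two consecutive paths $\alpha_r,\alpha_{r+1}$ is a cyclic chain of hexagons $1,\dots,\ell$. We have $\ell\geq2$ by Lemma \ref{labels}. The edge between $i$ and $i+1$ has trivalent end points. Let $i^+$ and $i^-$ be the third faces at these points, lying in the strips $r+1$ and $r-1$. Theorem \ref{cycle} applies with $Q_i=x_{i^+}x_{i^-}$.

Each of the two zig-zag paths through this edge separates $i^+$ from $i^-$ and $i$ from $i+1$, and its contributions to the following sum cancel:
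\[
d(i^+)+d(i^-)-d(i)-d(i+1)=s_{r+1}+s_{r-1}-2s_r=\alpha_{r+1}-\alpha_r .
\]
If $Q$ has class $(e,a)$, the new variables therefore have classes $(1-e,\ d(i)+\alpha_{r+1}-\alpha_r-a)$. If $e>0$, Proposition \ref{theta} forces all of these to vanish, although $d(1)\ne d(2)$. So $Q=1$ and $\rho_{E,r}$ is realized. Together with Step 1, this realizes all of $A_N\rtimes\prod_ES_{|E|}$.

\textit{Step 3.} Let $M\in GL(H)$. Let $\Gamma^M$ be the image of $\Gamma$ under the corresponding linear map of $\T$, with the colours exchanged if $\det M=-1$. It is minimal and has the same matrix $B$. Its zig-zag paths are the images of those of $\Gamma$, with classes $M[\alpha]$, and intersection numbers are multiplied by $\det M$.

If $M$ preserves the multiset of classes $[\alpha]$, then $\Gamma^M$ has polygon $N$, so it is related to $\Gamma$ by elementary transformations. These realize an affine map with linear part $\det(M)\sigma$, for some $\sigma\in\Sym(N)$ with $M_\sigma=M$.
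\end{proof}

Step 3 also shows that the mutation class of $B$ depends only on $N$ up to affine lattice automorphisms.

\subsection{Hyperelliptic polygons}

The move below is the zig-zag mutation of length four from \cite{HN,BGMS}. We include a proof of the properties that we use.

\begin{proposition}\label{flat}
The quivers of $N$ and $N^\flat$ are mutation equivalent.
\end{proposition}
\begin{proof}
It suffices to show that one unit of length can be moved from the bottom row of a hyperelliptic polygon to the top row. Take an isoradial graph and a zig-zag path $\alpha$ of class $(1,0)$. It has $\sum_\beta|\langle\alpha,\beta\rangle|=4$ edges. After expanding vertices, we may assume that its vertices $v_0,\dots,v_3$ are trivalent and that their third edges, which we call legs, are distinct.

Identify a collar of $\alpha$ with $(\R/4\Z)\times[-1,1]$ so that $v_r=(r,0)$. The legs point up from the black vertices $v_0,v_2$ and down from the white vertices $v_1,v_3$. Make three changes:
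\begin{enumerate}
\item exchange the colours of the $v_r$;
\item insert a $2$-valent vertex in each leg;
\item bend the upper legs so that the one from $v_r$ leaves the collar at $(r-2,1)$.
\end{enumerate}

The legs contribute nothing to $B$, either before or after, since their arrows cancel in pairs. The edges of $\alpha$ contribute an oriented $4$-cycle that alternates between the two upper and the two lower faces. The first change reverses this cycle. The third change exchanges the upper faces, and so reverses it again. Hence $B$ is unchanged.

The path $\alpha$ is reversed. An upward zig-zag path crosses the collar with horizontal displacement $-1$, both before and after. A downward one has displacement $-1$ before and $3$ after. So the classes $(x,y)$ with $y<0$ become $(x+|y|,y)$, and all other classes except $[\alpha]$ are unchanged. Up to a shear, this is the required change of polygon.

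It remains to check minimality. The lifts of $\alpha$ cut the plane into strips. Every non-horizontal lifted path crosses each strip once and each lift of $\alpha$ once, so there are no loops or self-intersections. Two upward paths cross in the same pattern as two upward paths of the old graph. The same holds for two downward paths, and for any pair that includes a horizontal path other than $\alpha$. An upward and a downward path traverse the strips in opposite orders. Within a strip they cross as in the old graph, except that a crossing on a leg is replaced by an antiparallel bigon at the end of the strip. So there are no parallel bigons.
\end{proof}

\section{Cluster transformations and the spectral transform}\label{sec:upper}

In this section $\Gamma$ and $\Gamma'$ are isoradial, and $\varphi:\Gamma\to\Gamma'$ is a cluster transformation with seed $\s$. Since mutation preserves the rank of $B$, the polygons $N$ and $N'$ have the same $g$.

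\subsection{The homomorphism $\Psi$ and the discrete Abel map}

\begin{proposition}\label{degone}
Every $x_{i;\s}$ has degree one, and $\varphi$ restricts to a birational map $\cX^1\dashrightarrow\cX'^1$.
\end{proposition}
\begin{proof}
The affine functions $\lambda:A_N\to\Q$ form a space of dimension $|Z|-2$. By (\ref{balance}) and Lemma \ref{labels}, the map $\lambda\mapsto\lambda\circ d$ embeds this space in $\ker B\otimes\Q$, which has the same dimension. So the integer grading $k$ with $k_\s=(1,\dots,1)$ has the form $\lambda\circ d$.

By Proposition \ref{theta} for $\Gamma'$, every cluster variable has nonnegative $k$-weight. By Proposition \ref{realize}, every $(1,a)$ is the class of a cluster variable, and that variable has $k$-weight $\lambda(a)$. Thus $\lambda$ is nonnegative on $A_N$, and therefore constant. Now $\lambda\cdot\deg x_{i;\s}=1$ with both factors nonnegative integers, so both equal $1$.

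By (\ref{casimir}), $\prod_jX_{j;\s}=X^\delta$. Both $\varphi$ and its inverse are defined at all positive points, and these are Zariski dense in $\cX^1$ and $\cX'^1$.
\end{proof}

Write $(1,a_i)$ for the class of $x_{i;\s}$.

\begin{proposition}\label{fibres}
The map $\varphi$ covers a birational map $\bar\varphi:\cM\dashrightarrow\cM'$. For a very general curve $C$ with image $C'$, it restricts to an isomorphism of varieties $\varphi_C:J\to J'$, and $\varphi_C^*\Theta'_{d'(i)}=\Theta_{a_i}$ for all $i$.
\end{proposition}
\begin{proof}
Let $h'$ be a Hamiltonian of $\Gamma'$. By (\ref{mutation}), $(1+X_{i;\s})/x_{i;\s}$ is a unit of $L_{\mu_i\s}$. So Lemma \ref{ham} gives $\varphi^*h'\in\cU_\s$, and $\cU_\s=\cU$ by Corollary \ref{upper}. By Proposition \ref{theta}, $\varphi^*h'$ is holomorphic on $J$, hence constant. Therefore $\varphi^*\C(\cM')\subset\C(\cM)$. The same applies to $\varphi^{-1}$, which gives $\bar\varphi$. A birational map of abelian varieties is an isomorphism, which gives $\varphi_C$.

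Compute the divisor of $\varphi^*X'_j=X_{j;\s}$ on $J$ in two ways, using (\ref{divX}) and Proposition \ref{theta}:
\[
\sum_ib'_{ij}\,\varphi_C^*\Theta'_{d'(i)}=\sum_ib'_{ij}\,\Theta_{a_i}\qquad\text{for all }j.
\]
The $|I|$ prime divisors on the left are distinct, and each occurs for some $j$ because $B'$ has no zero row. So there is a permutation $\pi$ with $\varphi_C^*\Theta'_{d'(i)}=\Theta_{a_{\pi i}}$, and the rows $i$ and $\pi i$ of $B'$ are equal.

At a general point of this divisor we have $X_{i;\s}=-1$ by Lemma \ref{minusone}. We also have $X_{\pi i;\s}=-1$ there, by the exchange relation at $\pi i$, because the mutated variable is holomorphic and the other variables of $\s$ do not vanish. The ratio $X'_i/X'_{\pi i}$ is a Casimir, so it equals $1$ on a very general $J'$, and hence on $\cX'^1$. This forces $\pi i=i$.
\end{proof}

Write $\varphi_C(t)=\Lambda t+t_0$. By Proposition \ref{fibres}, $\Lambda$ is an isomorphism of principally polarized Jacobians, and $\varphi_C^*\Theta'_a=\Theta_{\Lambda^{-1}a+\mathrm{const}}$ for all $a\in J'$. This affine map sends $d'(i)$ to $a_i$. By Lemma \ref{labels}, applied also to $\varphi^{-1}$, it restricts to an affine bijection
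\[
\Psi(\varphi):A_{N'}\to A_N,\qquad d'(i)\mapsto a_i .
\]
The formula $d'(i)\mapsto a_i$ shows that $\Psi(\varphi)$ does not depend on $C$. The construction shows that it depends only on the birational map $\varphi$, and that $\Psi$ is a homomorphism from $\cG_N$ to the affine group of $A_N$. Its image is the group of realized maps.

By the Torelli theorem, $\Lambda=\epsilon\kappa_*$ for a sign $\epsilon$ and an isomorphism $\kappa:C\to C'$. The linear part of $\Psi(\varphi)$ is then $\epsilon\kappa^*$. If $C$ is hyperelliptic, we may replace $(\kappa,\epsilon)$ by $(\kappa\iota,-\epsilon)$.

\subsection{Points at infinity}

\begin{proposition}\label{infinity}
If $N=N^\flat$ and $N'=N'^\flat$, then $\kappa$ can be chosen so that $\kappa(Z)=Z'$. In that case there is $M\in GL(H)$ with $[\kappa\alpha]=M[\alpha]$ for all $\alpha\in Z$.
\end{proposition}
\begin{proof}
The second claim follows from the first. Indeed, $\kappa$ preserves principal divisors, and by Theorem \ref{tech}(1) those supported at infinity form the subgroup $H$.

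The set $\kappa^{-1}(Z')$ has at least three points, and their differences lie in $A_N$. Apply Theorem \ref{tech}(2) to it, and likewise to $\kappa(Z)$. If the curves are not hyperelliptic, we get $\kappa(Z)=Z'$. Otherwise we get $\kappa(Z\cup\iota Z)=Z'\cup\iota Z'$.

In the hyperelliptic case we can write
\[
P=w^2+a_1(z)w+a_0(z),\qquad\iota(z,w)=(z,a_0(z)/w).
\]
Let $z_1,\dots,z_k$ be the roots of $a_0$ in $\C^*$, and let $e_r$ be the point $(z_r,0)$. Then $Z$ consists of the $e_r$ and all points over $z=0,\infty$. So $Z\cup\iota Z$ is the preimage of $S:=\{0,\infty,z_1,\dots,z_k\}$, and $\kappa$ covers a M\"obius map $\mu$ with $\mu(S)=S'$. If $k=0$ we are done, so assume $k\ge1$.

Consider a function whose divisor is supported on $Z\cup\iota Z$. Multiplying by powers of the $z-z_r$ removes the points $\iota e_r$ from its divisor, and the result is a monomial by Theorem \ref{tech}(1). So modulo $\C(z)^*$ these functions form an infinite cyclic group generated by $w$. After composing $\kappa$ with $\iota$ if necessary, we have $\kappa^*w'\in\C(z)^*w$, and hence
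\[
\kappa^*(w'/\iota^*w')=w/\iota^*w .
\]
The point $e_r$ is the zero of $w/\iota^*w$ over $z_r$. It therefore suffices to show that $\mu$ preserves $\{0,\infty\}$.

Suppose that this fails for a Zariski dense set of curves. We may assume that the bijection $S\to S'$ is the same for all of them and, say, that $\mu(z_1)=0$. The function
\[
\psi:=a_1^2/a_0=2+w/\iota^*w+\iota^*w/w
\]
satisfies $\psi'\circ\mu=\psi$. It has a simple pole at $z_1$, so $\psi'$ has a simple pole at $0$. This means that the lowest term of $a_1'(z')w'$ lies at a vertex of $N'$.

Let $\xi$ be the coordinate on $\PP^1$ that takes the values $0,1,\infty$ at $z_1,0,\infty$, and put $\xi':=\xi\circ\mu^{-1}$. Then
\[
(\xi\psi)(z_1)=(\xi'\psi')(0)
\]
is an identity of rational functions on $\cM$. The right side is an invariant rational function of $P'_\partial$, and so a function of the Casimirs of $\Gamma'$. By (\ref{casimir}), its pullback is a function of the Casimirs of $\Gamma$, so it is independent of the interior coefficients of $P$. The left side is $a_1(z_1)^2$ times a nonzero function of $P_\partial$, and it does depend on them. This is a contradiction.
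\end{proof}

\begin{theorem}\label{equiv}
The quivers of $N$ and $N'$ are mutation equivalent if and only if $N^\flat$ and $N'^\flat$ are related by an affine lattice automorphism.
\end{theorem}
\begin{proof}
By Proposition \ref{flat} we may replace $N,N'$ by $N^\flat,N'^\flat$. One direction is Step 3 of Proposition \ref{realize}, and the other is Proposition \ref{infinity}.
\end{proof}

\subsection{Kernel and image of $\Psi$}

Now let $\Gamma'=\Gamma$.

\begin{lemma}\label{pm}
If the linear part of $\Psi(\varphi)$ is $\eta=\pm1$, then $\bar\varphi$ is the identity and $\Lambda=\eta$.
\end{lemma}
\begin{proof}
For $\alpha\in Z$, let $p_\alpha\in C$ be the preimage under $\kappa$ of the point of $C'$ marked by $\alpha$. Then $\epsilon\eta\,(p_\alpha-p_\beta)\sim\alpha-\beta$ for all $\alpha,\beta$. If $C$ is hyperelliptic, we can arrange $\epsilon=\eta$. If it is not, then $\epsilon=-\eta$ would make all the divisors $p_\alpha+\alpha$ linearly equivalent, hence equal, which is impossible as $|Z|\ge3$.

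So $\epsilon=\eta$, and Lemma \ref{triple} gives $p_\alpha=\alpha$. Hence $\kappa$ pulls back each character to a constant multiple of itself. It is therefore a translation by an element of $T$, and $C$ and $C'$ define the same point of $\cM$.
\end{proof}

\begin{theorem}\label{main}
Suppose $N=N^\flat$. Then $\Psi$ is an isomorphism from $\cG_N$ onto $A_N\rtimes W_N$. The map $\Sym(N)\to W_N$ is bijective, unless $N$ is hyperelliptic and has no horizontal side, in which case its kernel has order two.
\end{theorem}

Together with Proposition \ref{flat}, this proves Theorem \ref{intromain}.

\begin{proof}
\textit{Injectivity.} Suppose $\Psi(\varphi)$ is the identity. By Lemma \ref{pm}, $\varphi_C$ is a translation of $J$. It preserves $\Theta_0$, so it is the identity. Thus $\varphi$ is the identity on $\cX^1$, and by Lemma \ref{rigid} it is the identity on $\cX$.

\textit{The image.} By Proposition \ref{realize}, the image contains $A_N\rtimes W_N$. By Proposition \ref{infinity}, all linear parts lie in $\pm W_N$. It remains to rule out that $\tau:=\Psi(\varphi)$ has linear part $-1$. In that case $\bar\varphi$ is the identity by Lemma \ref{pm}, so $\varphi^*$ fixes every Casimir on $\cX^1$.

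For an affine function $\lambda:A_N\to\Z$, equation (\ref{casimir}) reads $\varphi^*X^{\lambda\circ\tau\circ d}=X^{\lambda\circ d}$. Hence $\lambda\circ\tau-\lambda$ is constant on the labels, and so on $A_N$. As $\tau$ has linear part $-1$, every such $\lambda$ is constant. Therefore $A_N$ is finite and $|Z|=3$.

So $N$ is a triangle with primitive sides, and we may take $\Gamma$ to be a honeycomb graph. Here $|A_N|=2\operatorname{Area}(N)=|I|$, so $d$ identifies $I$ with $A_N$. The entry $b_{ij}$ depends only on $i-j$, which gives $b_{\tau i,\tau j}=-b_{ij}$. By (\ref{divX}) and Proposition \ref{fibres}, the function $\varphi^*X_j\cdot X_{\tau j}$ has zero divisor on $J$, so it is constant. Both factors equal $-1$ on $\Theta_{\tau j}$, so $\varphi^*X_j=X_{\tau j}^{-1}$ on $\cX^1$. Lemma \ref{rigid} now gives $X_iX_{\tau j}=1$ on $\cX^1$ for some $i$, which is false because $|I|\ge3$.

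\textit{The finite group.} Suppose $\det(M_\sigma)\sigma$ is the identity on $A_N$. If $\det M_\sigma=1$, then $\sigma$ is the identity by Lemma \ref{triple}. If $\det M_\sigma=-1$, the divisors $\alpha+\sigma\alpha$ are all linearly equivalent and are not all equal. Then $C$ is hyperelliptic and $\sigma=\iota|_Z$. In the notation of Proposition \ref{infinity}, $\iota$ preserves $Z$ exactly when $k=0$, that is, when $N$ has no horizontal side. In that case $a_0$ is a monomial, so $\iota$ comes from a lattice reflection, and $\iota|_Z$ is a nontrivial element of the kernel.
\end{proof}

\section{Proof of Theorem \ref{tech}}\label{sec:tech}

Fix a general $P_\partial\in\cP_\partial$, and for $c\in\C^g$ put $P_c:=P_\partial+\sum_mc_m\chi^m$, where $m$ runs over the interior lattice points of $N$. Let
\[
\cC:=\{(c,x)\in\C^g\times T:P_c(x)=0\}.
\]
Solving for one of the $c_m$ gives $\cC\cong\C^{g-1}\times T$. So every divisor on $\cC$ is principal, and every unit is a constant times a character.

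\begin{lemma}\label{irred}
Every $P_c$ is irreducible.
\end{lemma}
\begin{proof}
A factorization into two non-monomials would split $Z$ into two nonempty subsets. Going around the Newton polygon of one factor shows that the product of the $u_\alpha$ over the corresponding subset is $1$. For general $P_\partial$, no proper nonempty subset has this property.
\end{proof}

\begin{proposition}\label{sections}
Let $x:\C^g\dashrightarrow T$ be a rational map with $P_c(x(c))=0$. Then $N$ is hyperelliptic, and $\iota x(c)$ is a point at infinity.
\end{proposition}
\begin{proof}
\textit{Step 1. The image of $x$ is a curve.} We use Mumford's trace argument \cite{Mum}. The closure of the graph of $x$ is the divisor of a function $G$ on $\cC$. Over a small enough Zariski open set $U\subset\C^g$, compactify $\cC$ to a smooth proper family $\overline\cC$. Then $\dv G=x+\sum_\alpha n_\alpha\alpha$ on $\overline\cC$, and $G$ defines a finite map $\overline\cC\to U\times\PP^1$.

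Let $\Omega$ be the pullback of $d\log z\wedge d\log w$ from $T$. Near the section $\alpha$, choose the characters $z,w$ so that $w$ is a local equation of the section. Then $z=z_\alpha+w\,h(c,w)$, where the constant $z_\alpha\ne0$ does not depend on $c$. So $\Omega=\pm dh\wedge dw/z$ is holomorphic there, and it pulls back to zero on the section.

The trace of $\Omega$ is a holomorphic $2$-form on $U\times\PP^1$, so it comes from $U$. Comparing its restrictions to $U\times\{0\}$ and $U\times\{\infty\}$ gives $x^*\Omega=0$. Thus $x$ is not dominant. It is not constant either, since no point of $T$ lies on all the curves. So the closure of its image is an irreducible curve $Y\subset T$.

\textit{Step 2. The curve $Y$ maps to a line.} The preimage of $Y$ in $\cC$ is $\C^{g-1}\times Y$. It is irreducible of dimension $g$ and contains the graph of $x$, so it maps birationally to $\C^g$. That is, a general $P_c$ vanishes at exactly one point of $Y$.

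Let $V$ be the $(g+1)$-dimensional space spanned by $P_\partial$ and the interior monomials. It follows that $V$ maps $Y$ birationally onto a line in $\PP^g$. So the subspace $V_Y\subset V$ of elements vanishing on $Y$ has dimension $g-1\geq1$.

\textit{Step 3. The space $V_Y$ contains no $P_c$.} Otherwise $Y=\{P_c=0\}$ by Lemma \ref{irred}, so $V_Y=\C P_c$ and $g=2$. The ratio of the two interior monomials would then have degree one on $Y$. But this degree is a lattice width of $N$, which is at least $2$.

\textit{End of the argument.} By Step 3, $V_Y$ is a hyperplane in the span of the interior monomials. So the ratios of these monomials are constant on $Y$. Hence the interior points are collinear and $Y=\{z=z_0\}$. Write
\[
P_c(z_0,w)=a_2(z_0)w^2+a_1(z_0)w+a_0(z_0).
\]
Only $a_1(z_0)$ varies with $c$, and for general $c$ there is exactly one root in $\C^*$. So $a_0(z_0)a_2(z_0)=0$, and the other point of the curve over $z_0$ lies at infinity.
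\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
Since $A_N$ is countable, it suffices to treat one divisor at a time in (1), and one pair of classes at a time in (2).

(1) Suppose that $D\in\Z^Z_0$ is principal on a Zariski dense set of curves. This is a closed condition on smooth curves. So by the seesaw principle, for general $P_\partial$ the divisor $D$ is that of a function $G$ on the generic curve over $\C^g$. The divisor of $G$ on $\cC$ does not dominate $\C^g$, so by Lemma \ref{irred} it is pulled back from $\C^g$. After dividing by a function of $c$, we may assume that $G$ is a unit, and so a character. Thus $D\in H$.

(2) Fix $a,a'\in A_N$. Consider the pairs $(P,p)$ for which there are $p',p''$ such that $p,p',p''$ are distinct, $p-p'\sim a$ and $p-p''\sim a'$. They form a constructible set, which has at most one point over each $P$ by Lemma \ref{triple}. If its image in $\cP$ is not dense, a very general curve has no such point. If the image is dense, $p$ is a rational section over $\cP$. Either this section is a point at infinity, or its restriction to a general slice $\{P_\partial\}\times\C^g$ satisfies the hypothesis of Proposition \ref{sections}.
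\end{proof}

\begin{thebibliography}{BGMS24}

\bibitem[BFZ05]{BFZ} A. Berenstein, S. Fomin and A. Zelevinsky, \textit{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

\bibitem[BGM18]{BGM} M. Bershtein, P. Gavrylenko and A. Marshakov, \textit{Cluster integrable systems, $q$-Painlev\'e equations and their quantization}, J. High Energy Phys. (2018).

\bibitem[BGMS24]{BGMS} M. Bershtein, P. Gavrylenko, A. Marshakov and M. Semenyakin, \textit{Cluster reductions, mutations, and $q$-Painlev\'e equations}, arXiv:2411.00325.

\bibitem[BCT23]{BCT} C. Boutillier, D. Cimasoni and B. de Tili\`ere, \textit{Minimal bipartite dimers and higher genus Harnack curves}, Probab. Math. Phys. 4 (2023).

\bibitem[Bro12]{Bro} N. Broomhead, \textit{Dimer models and Calabi--Yau algebras}, Mem. Amer. Math. Soc. 215 (2012).

\bibitem[DWZ10]{DWZ} H. Derksen, J. Weyman and A. Zelevinsky, \textit{Quivers with potentials and their representations II}, J. Amer. Math. Soc. 23 (2010).

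\bibitem[Fay73]{Fay} J. Fay, \textit{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[Foc15]{Fock} V. Fock, \textit{Inverse spectral problem for GK integrable systems}, arXiv:1503.00289.

\bibitem[FG09]{FG} V. Fock and A. Goncharov, \textit{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[FM16]{FM} V. Fock and A. Marshakov, \textit{Loop groups, clusters, dimers and integrable systems}, in Geometry and quantization of moduli spaces, Birkh\"auser, 2016.

\bibitem[FZ07]{FZ} S. Fomin and A. Zelevinsky, \textit{Cluster algebras IV: Coefficients}, Compos. Math. 143 (2007).

\bibitem[GGK22]{GGK} T. George, A. Goncharov and R. Kenyon, \textit{The inverse spectral map for dimers}, arXiv:2207.10146.

\bibitem[GI19]{GI} T. George and G. Inchiostro, \textit{The cluster modular group of the dimer model}, arXiv:1909.12896.

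\bibitem[GR22]{GR} T. George and S. Ramassamy, \textit{Discrete dynamics in cluster integrable systems from geometric $R$-matrix transformations}, arXiv:2208.10306.

\bibitem[GK13]{GK} A. Goncharov and R. Kenyon, \textit{Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem[GS18]{GS} A. Goncharov and L. Shen, \textit{Donaldson--Thomas transformations of moduli spaces of $G$-local systems}, Adv. Math. 327 (2018).

\bibitem[Gul08]{Gul} D. Gulotta, \textit{Properly ordered dimers, $R$-charges, and an efficient inverse algorithm}, J. High Energy Phys. (2008).

\bibitem[HN22]{HN} A. Higashitani and Y. Nakajima, \textit{Deformations of dimer models}, SIGMA 18 (2022), 030.

\bibitem[ILP19]{ILP} R. Inoue, T. Lam and P. Pylyavskyy, \textit{On the cluster nature and quantization of geometric $R$-matrices}, Publ. Res. Inst. Math. Sci. 55 (2019).

\bibitem[KS05]{KS} R. Kenyon and J.-M. Schlenker, \textit{Rhombic embeddings of planar quad-graphs}, Trans. Amer. Math. Soc. 357 (2005).

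\bibitem[Kho78]{Kho} A. Khovanskii, \textit{Newton polyhedra and the genus of complete intersections}, Funct. Anal. Appl. 12 (1978).

\bibitem[LS15]{LS} K. Lee and R. Schiffler, \textit{Positivity for cluster algebras}, Ann. of Math. 182 (2015).

\bibitem[MS19]{MS} A. Marshakov and M. Semenyakin, \textit{Cluster integrable systems and spin chains}, arXiv:1905.09921.

\bibitem[MOT23]{MOT} T. Masuda, N. Okubo and T. Tsuda, \textit{Birational Weyl group actions and $q$-Painlev\'e equations via mutation combinatorics in cluster algebras}, arXiv:2303.06704.

\bibitem[Mat86]{Mat} H. Matsumura, \textit{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[Miz20]{Miz} Y. Mizuno, \textit{$q$-Painlev\'e equations on cluster Poisson varieties via toric geometry}, arXiv:2008.11219.

\bibitem[Mum68]{Mum} D. Mumford, \textit{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1968).

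\bibitem[NZ12]{NZ} T. Nakanishi and A. Zelevinsky, \textit{On tropical dualities in cluster algebras}, Contemp. Math. 565 (2012).

\bibitem[qP26]{qP} \textit{Cluster realization of $q$-Painlev\'e symmetries revisited}, preprint, arXiv:2612.17090.

\end{thebibliography}

\end{document}
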